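# Finite groups with a fixed-point-free automorphism have bounded derived length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite group admitting a fixed-point-free automorphism of order $n$ is soluble of derived length bounded in terms of $n$ alone. This is the group analogue of Kreknin's 1963 theorem on Lie rings. It was previously known only when $n$ is a prime or $n=4$. The same conclusion follows for locally finite groups and for locally nilpotent groups.

## 1. Introduction

An automorphism $\varphi$ of a group $G$ is *fixed-point-free* if $C_G(\varphi)=1$. For Lie rings, the effect of such an automorphism is described by a classical theorem.

**Kreknin's theorem** [9]. *A Lie ring $L$ with an automorphism $\varphi$ such that $\varphi^n=1$ and $C_L(\varphi)=0$ is soluble of derived length at most $2^n$.*

It is a long-standing conjecture that the derived length of a finite group $G$ with a fixed-point-free automorphism $\varphi$ of order $n$ is likewise bounded in terms of $n$. The conjecture is discussed in [7]. It is recorded as open by Khukhro [6] in 2025 and by Burde and Moens [1] in November 2026.

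### Previous results

- The group $G$ is soluble. This is a consequence of the classification of finite simple groups (Rowley [11]).
- The Fitting height of $G$ is bounded in terms of $n$ (Dade [2], with an improved bound by Jabara [5]). This reduces the conjecture to $p$-groups.
- The conjecture holds if $n$ is prime (Thompson [14], Higman [4], Kreknin and Kostrikin [10]) or $n=4$ (Kovács [8]).
- For other $n$, bounds were known only under additional hypotheses. Shalev [12] bounded the derived length in terms of the rank of $G$ when $(|G|,n)=1$. For $n=2^k$, Shumyatsky bounded it in terms of $n$ and $c$ when $C_G(\varphi^{n/2})$ is nilpotent of class $c$; see [7] for this result and an extension.

The obstacle is that the derived length of a $p$-group is not controlled by that of its associated Lie ring.

### New results

We prove the conjecture in full.

**Theorem A.** *There is a function $f$ such that every finite group $G$ with an automorphism $\varphi$ satisfying $\varphi^n=1$ and $C_G(\varphi)=1$ is soluble of derived length at most $f(n)$.*

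The essential case is the following. Its proof uses no substantial result other than Kreknin's theorem.

**Theorem B.** *Let $p\nmid n$. A finite $p$-group with a fixed-point-free automorphism of order dividing $n$ has derived length bounded in terms of $n$, independently of $p$.*

**Corollary C.** *Let $\varphi$ be an automorphism of order $n$ of a group $G$.*

1. *If $C_G(\varphi)=1$ and $G$ is locally finite or locally nilpotent, then $G$ is soluble of derived length at most $f(n)+2^n$.*
2. *If $G$ is profinite of order coprime to $n$, $\varphi$ is continuous and $C_G(\varphi)=1$, then $G$ is soluble of derived length at most $f(n)$.*
3. *If $G$ is finite of order coprime to $n$ and $|C_G(\varphi)|=r$, then the soluble radical of $G$ has index bounded in terms of $n$ and $r$, and derived length at most $(f(n)+1)(1+\log_2 r)$.*

### Method

Our strategy resembles the one that Shumyatsky and Silveira [13] used for automorphisms with Engel fixed points. They work with a Lie *ring* extended by a root of unity, and use eigenvectors to obtain a nilpotency statement that is uniform in $p$. They return to the group through an inclusion $\gamma_c(R)^e\le\gamma_c(R)^{pe}$ in a powerful $p$-group $R$, which forces both sides to be trivial. Arguments of this last kind go back to Shalev's work on automorphisms.

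Here no powerful subgroup of bounded index is available. We work with modules and powers of augmentation ideals rather than power subgroups. For a suitable term $K$ of the derived series of $G$, suitable modules $V$, and all $\varphi$-invariant normal subgroups $N$, we prove
$$V\,I([N,K])^{s}\subseteq V\,I(N)^{s+1},\qquad V\,I([N,K])^{m}\subseteq V\,I(N'),$$
with $s$ and $m$ bounded in terms of $n$. Iterating the first inclusion along the lower central series of $K$ gains an exponential factor in the exponent. The second inclusion closes the loop at the cost of only a constant factor. Together they force a term of that series to act nilpotently with bounded index.

The new ingredients are an induction on the number of eigenvalues of $\varphi$ on $V$, together with Lemmas 1, 5 and 8. Reordering commuting eigenvectors so as to reach a missing eigenvalue is an idea from [4, 10]. The use of square-zero variables for linearization is standard.

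## 2. Notation and elementary lemmas

In Sections 2–6 we fix $n\ge2$ and a prime $p\nmid n$. *Bounded* means bounded in terms of $n$ alone. Put $A=\mathbb Z/n\mathbb Z$ and $\mathcal O=\mathbb Z[\omega]$, where $\omega$ is a primitive $n$th root of unity. Let $\langle\varphi\rangle$ be cyclic of order $n$.

A *$\varphi$-group* is a finite $p$-group $G$ with an action of $\langle\varphi\rangle$, not necessarily faithful. Write $G\langle\varphi\rangle$ for the semidirect product. A *$G$-module* always means a right $\mathcal O[G\langle\varphi\rangle]$-module of finite $p$-power order. In particular, $G$-submodules are $\varphi$-invariant. All operators act on the right.

**Weights.** A $G$-module decomposes as
$$V=\bigoplus_{i\in A}V_i,\qquad V_i=\{v:v\varphi=\omega^iv\},$$
with projections $e_i=n^{-1}\sum_{j=0}^{n-1}\omega^{-ij}\varphi^j$. Its *support* is $\operatorname{supp}V=\{i:V_i\neq0\}$. The functors $V\mapsto V_i$ are exact.

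Let $\operatorname{wt}G$, the set of *weights* of $G$, be the union of the supports of $M\otimes_{\mathbb Z}\mathcal O$, where $M$ runs over the composition factors of $G$ as a group with operator $\varphi$. By the Jordan–Hölder theorem:

- $\operatorname{wt}G=\operatorname{wt}N\cup\operatorname{wt}(G/N)$ for every $\varphi$-invariant normal subgroup $N$;
- the weights of every $\varphi$-invariant section of $G$ lie in $\operatorname{wt}G$;
- if $G$ is abelian, then $\operatorname{wt}G=\operatorname{supp}(G\otimes\mathcal O)$.

If $C_G(\varphi)=1$, then $0\notin\operatorname{wt}G$, by coprime action.

**Operators.** The ring $\operatorname{End}V=\operatorname{End}_{\mathcal O}V$ is a $G$-module under conjugation, and $V_c(\operatorname{End}V)_i\subseteq V_{c+i}$. For $\mathcal O$-submodules $X,Y$ of $\operatorname{End}V$, we write $XY$ for the span of the products $xy$, and $[X,Y]$ for the span of the brackets $[x,y]=xy-yx$. Powers $X^s$ refer to the associative product. For a subgroup $K\le G$, we write $[X,K]$ for the span of the elements $x^g-x$ with $x\in X$ and $g\in K$.

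We often use the following observation. If $X$ preserves a filtration of $V$ with $r$ factors, and $X^s$ annihilates each factor, then $X^{rs}=0$.

**Augmentation ideals.** For $N\le G$, let $I(N)$ be the augmentation ideal of $\mathcal O[N]$. It acts nilpotently on every $G$-module $V$, because $V\rtimes N$ is a finite $p$-group. If $N$ is normal and $\varphi$-invariant, each $VI(N)^j$ is a $G$-submodule. We also use the standard inclusions
$$I(\gamma_j(N))\subseteq I(N)^j,\qquad N^{(j)}\le\gamma_{j+1}(N).\tag{1}$$

Let $E=\mathcal O[\varepsilon_1,\dots,\varepsilon_r]/(\varepsilon_1^2,\dots,\varepsilon_r^2)$, where $r\geq0$ is arbitrary. Call an element of $\operatorname{End}V\otimes_{\mathcal O}E$ *admissible* if its constant term is the operator induced by an element of $G$. Admissible elements are invertible.

**Lemma 1.** *Let $V$ be a $G$-module, and let $\Sigma\subseteq A$ be a nonempty set containing $\operatorname{supp}V$. For each $c\in\Sigma$, let $\tau_c$ be admissible and let $u_c\in\operatorname{End}V$ satisfy $V_cu_c=0$. If the elements $t_c=\tau_c^{-1}u_c\tau_c$ commute pairwise, then $\prod_{c\in\Sigma}t_c=0$.*

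*Proof.* Put $\theta=\sum_{c\in\Sigma}e_c\tau_c$. Its constant term has the form $1+\sum_c e_c(g_c-1)$ with $g_c\in G$. The last sum maps $VI(G)^j$ into $VI(G)^{j+1}$ for every $j$, so it is nilpotent. Hence $\theta$ is invertible.

For each $c$ we have $e_c\tau_ct_c=e_cu_c\tau_c=0$. Since the $t_c$ commute, it follows that $\theta\prod_c t_c=0$. ∎

**Lemma 2.** *Let $V$ and $\Sigma$ be as in Lemma 1. Let $W$ and $L$ be $G$-submodules of $\operatorname{End}V$ with $[W,W]=0$ and $[W,L]\subseteq W$. Then there are $G$-submodules $J_c\subseteq W$, for $c\in\Sigma$, such that*
$$[J_c,L]\subseteq J_c,\qquad \operatorname{supp}(W/J_c)\subseteq\Sigma-c,\qquad\prod_{c\in\Sigma}J_c=0.$$

*Proof.* Let $J_c$ be the span of all left-normed brackets
$$[w^g,x_1,\dots,x_t],\tag{2}$$
where $t\ge0$, $g\in G$, $x_j\in L$, and $w\in W_i$ for some $i$ with $c+i\notin\Sigma$. This is a $G$-submodule with the first two properties.

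In (2) we have $V_cw=0$. The element $\tau=g(1+x_1\varepsilon_1)\cdots(1+x_t\varepsilon_t)$ is admissible. All coefficients of $\tau^{-1}w\tau$ lie in $W$, and the coefficient of $\varepsilon_1\cdots\varepsilon_t$ is (2).

Choose one element (2) for each $c\in\Sigma$, and use disjoint sets of variables for different $c$. The corresponding elements $\tau^{-1}w\tau$ commute, so their product is zero by Lemma 1. Taking the coefficient of the product of all the variables shows that the product of the chosen elements is zero. ∎

**Lemma 3.** *Let $Y,Y_1,\dots,Y_q$ be $\mathcal O$-submodules of a commutative $\mathcal O$-algebra, and let $k\ge1$. Suppose that for every $S\subseteq\{1,\dots,q\}$,*
$$\text{either}\quad \prod_{i\in S}Y_i^k=0\quad\text{or}\quad Y\subseteq\sum_{i\notin S}Y_i.$$
*Then $Y^{qk+1}=0$.*

*Proof.* We show by induction on $t$ that $Y^t$ lies in the sum of the products $\prod_iY_i^{t_i}$ with $\sum t_i=t$ and all $t_i\le k$. Take a nonzero such product and put $S=\{i:t_i=k\}$. The first alternative fails for $S$, so $Y\subseteq\sum_{i\notin S}Y_i$. This gives the induction step. For $t=qk+1$ there are no such products. ∎

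## 3. The two inductions

For $1\le d\le n$, let $\Omega_d$ be the set of nonzero elements of $A$ of order at most $d$. We prove the following by induction on $d$.

> $(*_d)$ The $\varphi$-groups $G$ with $\operatorname{wt}G\subseteq\Omega_d$ have bounded derived length.

Theorem B follows from $(*_n)$. The statement $(*_1)$ is trivial, and $\Omega_d=\Omega_{d-1}$ if $d\nmid n$. So fix a divisor $d>1$ of $n$, and a bounded number $l$ such that
$$\operatorname{wt}G\subseteq\Omega_{d-1}\ \Longrightarrow\ G^{(l)}=1.\tag{3}$$

Write $\Omega=\Omega_d$, and let $D$ be the subgroup of $A$ of order $d$. Call a subset of $A$ *thin* if it contains no coset of $D$. Subsets of thin sets are thin.

The set $\Omega$ is thin. Indeed, $D$ contains $0\notin\Omega$. If $c\notin D$, then $c+D$ contains a generator of the cyclic group $\langle c\rangle+D$, because a generator of a quotient of a finite cyclic group lifts to a generator. This element has order greater than $d$.

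**From here to the end of Section 6, all $\varphi$-groups have their weights in $\Omega$.** This condition passes to $\varphi$-invariant sections. We prove the following by induction on $m$.

> $P(m)$: There is a bounded number $a$ such that, for every such group $G$, the subgroup $G^{(a)}$ acts trivially on every $G$-module whose support is thin and has fewer than $m$ elements.

The statement $P(n)$ implies $(*_d)$. To see this, put $K=G^{(a)}$. The section $\gamma_2(K)/\gamma_4(K)$ is abelian, and its tensor product with $\mathcal O$ is a $G$-module with support in $\Omega$. So $K$ centralizes this section. Therefore $\gamma_3(K)=\gamma_4(K)$, whence $\gamma_3(K)=1$ and $G^{(a+2)}=1$.

The statement $P(1)$ is trivial. **Assume $P(m)$ for some $m$ with $1\le m<n$, with constant $a$, and fix a thin set $\Sigma$ of size $m$.** To prove $P(m+1)$, it suffices to find a bounded $a'$ such that $G^{(a')}$ acts trivially on every $G$-module with support in $\Sigma$.

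For $c\in\Sigma$, the set $\Sigma-c$ contains $0$, whereas $\Omega$ does not. Thus $\Omega\cap(\Sigma-c)$ is thin and has fewer than $m$ elements. Consequently:
$$G^{(a)}\text{ acts trivially on every $G$-module with support in }\Omega\cap(\Sigma-c).\tag{4}$$

## 4. Lie rings of operators

A *triple* $(G,V,L)$ consists of a $\varphi$-group $G$, a $G$-module $V$ with $\operatorname{supp}V\subseteq\Sigma$, and a $G$-submodule $L\subseteq\operatorname{End}V$ with $[L,L]\subseteq L$ and $\operatorname{supp}L\subseteq\Omega$. Passing to a quotient of two $L$-invariant $G$-submodules of $V$, and to the image of $L$, gives another triple.

**Lemma 4.** *Let $(G,V,L)$ be a triple, and let $W$ be an abelian ideal of $L$ that is a $G$-submodule. Then there is an ideal $J$ of $L$, also a $G$-submodule, such that $[W,G^{(a)}]\subseteq J$ and $J^m=0$.*

*Proof.* Take the $J_c$ from Lemma 2 and put $J=\bigcap_cJ_c$. Then $J^m\subseteq\prod_cJ_c=0$. By (4), $G^{(a)}$ acts trivially on each $W/J_c$. ∎

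**Lemma 5.** *Let $(G,V,X)$ be a triple and put $Z=[X,X]$. Suppose that $[Z,X]=0$ and $[Z,G]=0$. Then $Y=[[X,G^{(a)}],X]$ satisfies $Y^r=0$ for some bounded $r$.*

*Proof.* Let $B=\{i\in A:\Sigma+i=\Sigma\}$. This is a subgroup of $A$, and $\Sigma$ is a union of cosets of $B$.

**Step 1. If $\operatorname{supp}Z\subseteq B$, then $Y^{nm+1}=0$.**

We apply Lemma 3, in the commutative algebra generated by $Z$, to the submodules $Y_i=[X_i,X]$ for $i\in\Omega$, with $k=m$. Let $S\subseteq\Omega$.

*Suppose that $|S|<m$.* Let $U$ be the $G$-submodule generated by the $X_i$ with $i\notin S$. Then $\operatorname{supp}(X/U)\subseteq S$, so $[X,G^{(a)}]\subseteq U$ by $P(m)$. Since $G$ centralizes $Z$, we have $[x^g,y]=[x,y^{g^{-1}}]$ for $x,y\in X$ and $g\in G$. Hence
$$Y\subseteq[U,X]\subseteq\sum_{i\in\Omega\setminus S}Y_i.$$

*Suppose that $|S|\ge m$.* We show that $\prod_{i\in S}Y_i^m=0$.

Construct a subset $T\subseteq S\setminus B$ as follows. Consider each unordered pair $\{C,-C\}$ of cosets of $B$ such that $C\ne B$ and $C\cup(-C)$ meets $S$. We allow $C=-C$.

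- If $C\neq-C$ and some $i\in C$ has both $i\in S$ and $-i\in S$, put one such pair $i,-i$ into $T$.
- Otherwise, put a single element of $S\cap(C\cup(-C))$ into $T$.

In the second case $|S\cap(C\cup(-C))|\le|B|$. It follows that $|S\setminus B|\le|T||B|$. Also $|S\cap B|<|B|$, because $0\notin S$. Therefore
$$|\Sigma|=m\le|S|<(|T|+1)|B|.$$
The elements of $T\cup\{0\}$ lie in distinct cosets of $B$, and $\Sigma$ is a union of at most $|T|$ cosets. So for each $c\in\Sigma$ we can choose $i(c)\in T$ with
$$(c+i(c)+B)\cap\Sigma=\varnothing.\tag{5}$$
If $i,j\in T$ are distinct, then by construction $i+j=0$ or $i+j\notin B$. Since $\operatorname{supp}Z\subseteq B\setminus\{0\}$, we obtain
$$[X_i,X_j]=0\quad\text{for distinct }i,j\in T.\tag{6}$$

We claim that $\prod_{c\in\Sigma}Y_{i(c)}=0$. By linearity, it suffices to show that $\prod_cz_c=0$ whenever $z_c=[x_c,y_c]$ with $x_c\in X_{i(c)}$ and $y_c\in X_{j(c)}$ for some $j(c)\in A$. We may assume that every $z_c$ is nonzero, so that $i(c)+j(c)\in B$. By (5), $V_cx_c=0$. Define the data for Lemma 1 as follows.

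- If $2i(c)\in B$, then $j(c)\in i(c)+B$. So $V_cy_c=0$ by (5), and hence $V_cz_c=0$. Put $u_c=z_c$ and $\tau_c=1$. Then $t_c=z_c$.
- If $2i(c)\notin B$, put $u_c=x_c$ and $\tau_c=1+y_c\varepsilon_c$, with a new variable $\varepsilon_c$. Then $t_c=x_c+z_c\varepsilon_c$.

The $z_c$ are central in $X$. Any two elements $x_c$ occurring in the second case commute. This follows from (6) if their weights differ, and from $Z_{2i(c)}=0$ if their weights agree. Thus Lemma 1 gives $\prod_ct_c=0$. The coefficient of the product of all the variables is $\prod_cz_c$, which proves the claim.

Each $i\in S$ occurs at most $m$ times among the $i(c)$. Hence $\prod_{i\in S}Y_i^m=0$, and Lemma 3 completes Step 1.

**Step 2. The general case.**

Let $i\notin B$. Then $VZ_i^n$ is an $X$-invariant $G$-submodule of $V$. We have $V_cZ_i^n\subseteq V_c$, and $V_cZ_i^n=0$ unless $c+\langle i\rangle\subseteq\Sigma$. Since $i\notin B$, this last inclusion fails for some $c\in\Sigma$. So the support of $VZ_i^n$ is a proper subset of $\Sigma$. By $P(m)$, the group $G^{(a)}$ acts trivially on $VZ_i^n$. Consequently $[X,G^{(a)}]$, and hence $Y$, annihilates $VZ_i^n$.

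Put $M=\sum_{i\notin B}Z_i$ and consider the filtration
$$V\supseteq VM\supseteq\dots\supseteq VM^{n^2}\supseteq0$$
by $X$-invariant $G$-submodules. The term $VM^{n^2}$ lies in $\sum_{i\notin B}VZ_i^n$, so it is annihilated by $Y$. On every other factor $M$ acts as zero, so Step 1 applies to the induced triple. Hence $Y^{n^2(nm+1)+1}=0$. ∎

**Proposition 6.** *There are bounded numbers $b$ and $s\geq1$ such that $[L,G^{(b)}]^s=0$ for every triple $(G,V,L)$.*

*Proof.* We show by induction on $t$ that there are numbers $b_t,s_t$, bounded in terms of $n$ and $t$, such that $[L,G^{(b_t)}]^{s_t}=0$ for every triple in which $G$ centralizes $L^{(t)}$. This suffices, because $L_0=0$ and so $L^{(2^n)}=0$ by Kreknin's theorem. For $t=0$, take $b_0=0$ and $s_0=1$.

Let $t\ge1$ and suppose that $G$ centralizes $L^{(t)}$. Let $\Lambda$ be the centralizer of $L^{(t)}$ in $L$. It is a Lie subring and a $G$-submodule. For $z\in L^{(t)}$, $x\in L$ and $g\in G$, we have $[z,x^g]=[z,x]^g=[z,x]$. Hence
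$$[L,G]\subseteq\Lambda.\tag{7}$$

Put $X=\Lambda^{(t-1)}$ and $K=G^{(a)}$. Then $[X,X]\subseteq L^{(t)}$ is centralized by both $\Lambda$ and $G$. By Lemma 5, $Y=[[X,K],X]$ is nilpotent of bounded index. So the $VY^j$ form a filtration of bounded length by $\Lambda$-invariant $G$-submodules.

Let $\bar V$ be a factor of this filtration, and use bars for images in $\operatorname{End}\bar V$. Since $\bar Y=0$, the submodule $[\bar X,K]$ lies in the centre $W$ of $\bar X$. This centre is an abelian ideal of $\bar\Lambda$ and a $G$-submodule. Lemma 4 gives an ideal $J$ of $\bar\Lambda$, also a $G$-submodule, with $J^m=0$ and $[[\bar X,K],K]\subseteq J$. Refine the filtration by the submodules $\bar VJ^j$.

We obtain a filtration of $V$ of bounded length by $\Lambda$-invariant $G$-submodules, such that $[[X,K],K]$ annihilates every factor $V^*$. Let $\Lambda^*$ and $X^*$ denote the images in $\operatorname{End}V^*$. By (1), $K'$ centralizes $X^*=(\Lambda^*)^{(t-1)}$. The induction hypothesis therefore applies to each triple $(K',V^*,\Lambda^*)$.

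Put $H=G^{(a+1+b_{t-1})}$. It follows that $[\Lambda,H]^{s_t}=0$, where $s_t$ is a bounded multiple of $s_{t-1}$. Finally, (1) and (7) give
$$[L,H']\subseteq[[L,H],H]\subseteq[\Lambda,H].$$
So we may take $b_t=a+2+b_{t-1}$. ∎

**Corollary 7.** *Let $V$ be a $G$-module with support in $\Sigma$, and let $N$ be a $\varphi$-invariant normal subgroup of $G$. With $b$ and $s$ as in Proposition 6,*
$$V\,I([N,G^{(b)}])^s\subseteq V\,I(N)^{s+1}.$$

*Proof.* The graded $G$-module $\mathcal V=\bigoplus_{j\ge0}VI(N)^j/VI(N)^{j+1}$ has the same support as $V$. For $x\in\gamma_i(N)$, the element $x-1$ induces an operator $\rho_i(x)$ of degree $i$ on $\mathcal V$. In the group ring we have
$$xy-1=(x-1)+(y-1)+(x-1)(y-1),$$
$$x^{-1}y^{-1}xy-1=x^{-1}y^{-1}\big((x-1)(y-1)-(y-1)(x-1)\big).$$
These identities show that the $\rho_i$ define a $G\langle\varphi\rangle$-equivariant homomorphism of Lie rings
$$\Big(\bigoplus_{i\ge1}\gamma_i(N)/\gamma_{i+1}(N)\Big)\otimes\mathcal O\longrightarrow\operatorname{End}\mathcal V.$$
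Its image $L$ has support in $\operatorname{wt}N\subseteq\Omega$. So $(G,\mathcal V,L)$ is a triple.

For $x\in N$ and $g\in G$ we have $\rho_1(x^{-1}x^g)=\rho_1(x)^g-\rho_1(x)$. Thus $\rho_1$ maps $[N,G^{(b)}]$ into $[L,G^{(b)}]$. By Proposition 6, $\rho_1(y_1)\cdots\rho_1(y_s)=0$ for all $y_1,\dots,y_s\in[N,G^{(b)}]$. On the component of degree zero, this says that $V(y_1-1)\cdots(y_s-1)\subseteq VI(N)^{s+1}$. ∎

## 5. Abelian normal subgroups

Let $V$ be a $G$-module with support in $\Sigma$ on which $G$ acts faithfully. Let $W$ be an abelian $\varphi$-invariant normal subgroup of $G$. The $\mathcal O$-span $R$ of $W$ in $\operatorname{End}V$ is a commutative ring, on which $G\langle\varphi\rangle$ acts by conjugation.

For $x\in G\langle\varphi\rangle$, let $\mathfrak d(x)$ be the ideal of $R$ generated by all $r^x-r$ with $r\in R$. For a subgroup $P$, put $\mathfrak d(P)=\sum_{x\in P}\mathfrak d(x)$. Clearly $\mathfrak d(x^y)=\mathfrak d(x)^y$. The identity
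$$r^{xy}-r=\big((r^x)^y-r^x\big)+(r^x-r)$$
gives $\mathfrak d(xy)\subseteq\mathfrak d(x)+\mathfrak d(y)$. Hence
$$\mathfrak d(\langle x_1,\dots,x_t\rangle)=\mathfrak d(x_1)+\dots+\mathfrak d(x_t).\tag{8}$$

Put $\nu=n^2(n+1)$ and
$$\mathcal X=\{x\in G:\mathfrak d(x)^{\nu+1}=0\},\qquad H=\langle\mathcal X\rangle.$$
The set $\mathcal X$ is invariant under conjugation by $G\langle\varphi\rangle$.

**Lemma 8.** $G^{(l)}\le H$.

*Proof.* By (3), it suffices to show that $G/H$ has no weight of order $d$. Suppose that it has one. Choose a $\varphi$-invariant subgroup $P\le G$, minimal such that $PH/H$ has a weight of order $d$. Put $\bar P=P/\Phi(P)$.

By minimality, $\Phi(P)H/H$ has no weight of order $d$, so $\bar P$ has one. Also $P$ is not a product of two proper $\varphi$-invariant normal subgroups. By Maschke's theorem, $\bar P$ is therefore an irreducible $\mathbb F_p\langle\varphi\rangle$-module. In particular, $P$ can be generated by at most $n$ elements. Choose a generating set $F$ of $P$ with $1\in F$ and $|F|\le n+1$.

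If $i$ has order $d$ and $d\nmid k$, then $\omega^{ik}-1$ divides $n$ in $\mathcal O$. So $\varphi^k$ acts nontrivially on $\bar P$. By irreducibility,
$$\varphi^k-1\text{ is invertible on }\bar P\text{ whenever }d\nmid k.\tag{9}$$

We apply Lemma 3 to $Y=\mathfrak d(P)$ and the ideals $Y_{i,h}=(RR_i)^h$, indexed by $(i,h)\in A\times F$, with exponent $n$. Let $S\subseteq A\times F$. For $h\in F$, put $S_h=\{i:(i,h)\in S\}$, and let $k_h$ be the order of the subgroup $\langle S_h\rangle$ of $A$.

*Suppose that $d\mid k_h$ for some $h$.* Then $D\le\langle S_h\rangle$. We claim that $\prod_{i\in S_h}R_i^n=0$. Otherwise some product with $n$ factors from each $R_i$, $i\in S_h$, is nonzero on some $V_c$. Since $R$ is commutative, every subproduct is nonzero on $V_c$. The weights of the subproducts cover $\langle S_h\rangle$, so $c+D\subseteq\Sigma$. This is impossible, because $\Sigma$ is thin. Conjugating by $h$, we conclude that the product of the $n$th powers of the ideals indexed by $S$ is zero.

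*Suppose that $d\nmid k_h$ for every $h\in F$.* The element $\psi_h=\varphi^{k_h}$ centralizes $R_i$ for each $i\in S_h$. Hence
$$\mathfrak d(h^{-1}\psi_hh)\subseteq\sum_{i\notin S_h}Y_{i,h}.\tag{10}$$
Let $\Gamma=\langle h^{-1}\psi_hh:h\in F\rangle\le P\langle\varphi\rangle$. We claim that $P\le\Gamma$.

Let $Q$ be the image of $\Gamma\cap P$ in $\bar P$. It is invariant under every $\psi_h$. The group commutator $[h^{-1}\psi_hh,\psi_1]$ lies in $\Gamma\cap P$, and its image in $\bar P$, written additively, is
$$\bar h\,(1-\psi_h)(\psi_1-1).$$
By (9), the operator $(1-\psi_h)(\psi_1-1)$ is invertible on $\bar P$. It maps $Q$ into $Q$, hence onto $Q$. So $\bar h\in Q$ for all $h\in F$. Thus $Q=\bar P$, and therefore $\Gamma\cap P=P$. Now (8) and (10) give
$$\mathfrak d(P)\subseteq\mathfrak d(\Gamma)\subseteq\sum_{(i,h)\notin S}Y_{i,h}.$$

Lemma 3 yields $\mathfrak d(P)^{\nu+1}=0$. Hence $P\subseteq\mathcal X\subseteq H$, contrary to the choice of $P$. ∎

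**Proposition 9.** *There is a bounded number $b'$ such that, for every $G$-module $V$ with support in $\Sigma$ and every $\varphi$-invariant normal subgroup $N$ of $G$,*
$$V\,I([N,G^{(b')}])^m\subseteq V\,I(N').$$

*Proof.* Replace $V$ by $V/VI(N')$, and $G$ by the group it induces on this module. We may then assume that $G$ acts faithfully and that $N=W$ is abelian. We use the notation above, and must prove that $VI([W,G^{(b')}])^m=0$.

Apply Lemma 2 to the commutative $G$-submodule $R$, with $L=0$, and replace each resulting submodule by the ideal it generates. This gives $G\langle\varphi\rangle$-invariant ideals $J_c$ of $R$, for $c\in\Sigma$, with
$$\operatorname{supp}(R/J_c)\subseteq\Sigma-c,\qquad\prod_{c\in\Sigma}J_c=0.$$
It suffices to find a bounded $b'$ such that $[W,G^{(b')}]$ maps to $1$ in every $R/J_c$.

Fix $c$. For $U\le W$, let $\mathfrak a(U)$ be the ideal of $R/J_c$ generated by the images of the elements $u-1$ with $u\in U$.

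Let $G_0$ be any $\varphi$-invariant subgroup of $G$, and let $U\le W$ be $G_0\langle\varphi\rangle$-invariant. The map
$$U\to\mathfrak a(U)/\mathfrak a(U)^2,\qquad u\mapsto u-1,$$
is an equivariant homomorphism. The $\mathcal O$-span of its image is both a quotient of $U\otimes\mathcal O$ and a subquotient of $R/J_c$. It is therefore a $G_0$-module with support in $\Omega\cap(\Sigma-c)$. By (4), applied to $G_0$, the group $G_0^{(a)}$ acts trivially on it. That is,
$$\mathfrak a([U,G_0^{(a)}])\subseteq\mathfrak a(U)^2.\tag{11}$$

Define $U_1=[W,G_0^{(a)}]$ and $U_{j+1}=[U_j,G_0^{(a)}]$. Since $w^{-1}w^g-1=w^{-1}(w^g-w)$, the ideal $\mathfrak a(U_1)$ lies in the image of $\mathfrak d(G_0)$. By (11),
$$\mathfrak a(U_j)\text{ lies in the image of }\mathfrak d(G_0)^{2^{j-1}}\quad\text{for all }j\ge1.\tag{12}$$

Choose a bounded $j\geq 1$ with
$$2^{j-1}>\nu\, n\, j\,2^a.$$
Let $\delta_a$ be the derived word in $2^a$ variables: $\delta_0(x)=x$, and $\delta_{i+1}$ is the commutator of two copies of $\delta_i$ in disjoint sets of variables. Since $\mathcal X$ is a conjugation-invariant generating set of $H$, the group $K=H^{(a)}$ is generated by the set $\mathcal Y$ of values of $\delta_a$ on $\mathcal X$. As $W$ is abelian, the subgroup $[W,K,\dots,K]$, with $j$ copies of $K$, is generated by the group commutators
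$$u=[w,y_1,\dots,y_j],\qquad w\in W,\quad y_1,\dots,y_j\in\mathcal Y.$$

Fix such an element $u$. Let $G_0$ be generated by the $\langle\varphi\rangle$-orbits of the $j2^a$ elements of $\mathcal X$ used to write $y_1,\dots,y_j$. Then each $y_i$ lies in $G_0^{(a)}$, so $u\in U_j$. By (8), $\mathfrak d(G_0)$ is a sum of at most $nj2^a$ ideals, each of which has zero $(\nu+1)$st power. Hence
$$\mathfrak d(G_0)^{\nu nj2^a+1}=0.$$
By (12) and the choice of $j$, the element $u$ maps to $1$ in $R/J_c$.

Thus all of $[W,K,\dots,K]$ maps to $1$. By (1), so does its subgroup $[W,\gamma_j(K)]$. By Lemma 8, $G^{(l+a+j)}\le K^{(j)}\le\gamma_j(K)$. So we may take $b'=l+a+j$. ∎

## 6. Proof of Theorem B

Let $V$ be a $G$-module with support in $\Sigma$. Put
$$b''=\max(b,b'),\qquad K=G^{(b'')},\qquad I_j=I(\gamma_j(K)).$$
Apply Corollary 7 and Proposition 9 with $N=\gamma_j(K)$, noting that $[N,K]=\gamma_{j+1}(K)$ and $N'\le\gamma_{2j}(K)$. For every $G$-submodule $U$ of $V$ and every $j\ge1$, we obtain
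$$UI_{j+1}^{\,s}\subseteq UI_j^{\,s+1},\qquad UI_{j+1}^{\,m}\subseteq UI_{2j}.$$
The right-hand sides are again $G$-submodules, so both inclusions can be iterated. For all $j,t\ge1$,
$$VI_{j+1}^{\,st}\subseteq VI_j^{\,(s+1)t},\qquad VI_{j+1}^{\,mt}\subseteq VI_{2j}^{\,t}.\tag{13}$$

Choose a bounded $q$ with $(s+1)^q>ms^q$. Use the second inclusion of (13) once, with $j=q+1$, and then the first inclusion $q$ times:
$$VI_{q+2}^{\,ms^q}\subseteq VI_{2q+2}^{\,s^q}\subseteq VI_{2q+1}^{\,s^{q-1}(s+1)}\subseteq\dots\subseteq VI_{q+2}^{\,(s+1)^q}.$$
Thus $U=VI_{q+2}^{\,ms^q}$ satisfies $U\subseteq UI_{q+2}$. Since $I_{q+2}$ acts nilpotently on $V$, it follows that $U=0$.

By (1), $G^{(a')}$ acts trivially on $V$ for the bounded number
$$a'=b''+q+1+ms^q.$$
This proves $P(m+1)$. By induction $P(n)$ holds, and hence so does $(*_d)$, as shown in Section 3. This completes the induction on $d$ and proves Theorem B. ∎

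## 7. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* By Rowley's theorem [11], $G$ is soluble. By Dade's theorem [2], its Fitting height is bounded in terms of $n$. A fixed-point-free automorphism of a finite group induces a fixed-point-free automorphism on every invariant section. So it suffices to bound the derived length of a Sylow $p$-subgroup $P$ of a factor of the Fitting series.

Write $n=p^kn'$ with $p\nmid n'$, and put $\psi=\varphi^{p^k}$. On the $p$-group $C_P(\psi)$, the automorphism $\varphi$ has $p$-power order and no nontrivial fixed points. Hence $C_P(\psi)=1$. If $n'=1$, then $P=1$. Otherwise Theorem B applies to $P$, $\psi$ and the divisor $n'$ of $n$. ∎

*Proof of Corollary C.* (1) Every finite subset of $G$ lies in a finitely generated $\varphi$-invariant subgroup. So we may assume that $G$ is either finite, in which case Theorem A applies, or finitely generated and nilpotent.

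In the second case the torsion subgroup $T$ is finite, and has derived length at most $f(n)$. The map $t\mapsto t^{-1}t^\varphi$ is a bijection of $T$. If $\varphi$ fixes a coset $gT$, then $g^{-1}g^\varphi=t^{-1}t^\varphi$ for some $t\in T$. Then $gt^{-1}$ is fixed by $\varphi$, so $g\in T$.

Thus $\varphi$ is fixed-point-free on $G/T$. It is also fixed-point-free on the rational Mal'cev completion of $G/T$, which is torsion-free and in which every element has a positive power in $G/T$. By the Mal'cev correspondence and Kreknin's theorem, $G/T$ has derived length at most $2^n$.

(2) The $\varphi$-invariant open normal subgroups $N$ of $G$ have trivial intersection. By coprime action, $C_{G/N}(\varphi)=C_G(\varphi)N/N=1$ for each of them. Apply Theorem A to the quotients $G/N$.

(3) The bound on the index is Hartley's theorem [3]. So assume that $G$ is soluble, and put $h=f(n)+1$. By coprime action, the numbers of fixed points of $\varphi$ on the sections $G^{(jh)}/G^{((j+1)h)}$, for $j\ge0$, have product $r$. Hence $\varphi$ is fixed-point-free on one of these sections with $j\le\log_2r$. By Theorem A, $G^{(jh+h-1)}=G^{(jh+h)}$. Since $G$ is soluble, this subgroup is trivial. ∎
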